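\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\title[$L^p$-$L^q$ multipliers on locally symmetric spaces]{$L^p$-$L^q$ Fourier multipliers and sup-norms of cusp forms on locally symmetric spaces of finite volume}
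\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study H\"ormander type $L^p\to L^q$ multipliers, $1<p\le 2\le q<\infty$, on noncompact arithmetic quotients of symmetric spaces of arbitrary rank. When $p<q$, such a multiplier must vanish on the continuous spectrum. On the cuspidal spectrum we prove a multiplier theorem in which the dimension is replaced by a number $D$ computed from the heights of the rational roots, and we show that $D$ is optimal in every commensurability class. For $\GL(n)$ with $n\ge7$ we then treat individual eigenfunctions. The global sup-norm of a Hecke--Maass cusp form with regular spectral parameter of size $\lambda$ is shown to be comparable to that of its first Whittaker coefficient. Apart from an adjoint $L$-value, it lies between $\lambda^{c_n+\lfloor n/2\rfloor/6}$ and $\lambda^{c_n+\lfloor n/2\rfloor/2}$, where $c_n=n(n-1)(n-2)/12$. This improves both the lower bound of Brumley and Templier and the upper bound of Blomer, Harcos and Maga, and it reduces the gap between the exponents from about $n^3/24$ to at most $n/6$.
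\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A translation-invariant operator on $\R^d$ is described by its symbol, and one would like to read its mapping properties from that symbol. Criteria for boundedness on a single $L^p$ space usually involve derivatives. H\"ormander found that when the two exponents lie on opposite sides of $2$, a condition on size is enough.

\begin{theorem}[{\cite[Theorem 1.11]{Hor60}}]
Let $1<p\le2\le q<\infty$. If
\[
\sup_{t>0}\ t\,\big|\{\xi\in\R^d:|m(\xi)|>t\}\big|^{\frac1p-\frac1q}<\infty,
\]
then the Fourier multiplier operator with symbol $m$ maps $L^p(\R^d)$ to $L^q(\R^d)$.
\end{theorem}

Akylzhanov and Ruzhansky \cite{AR20} extended this result to unimodular groups. Rana and Ruzhansky \cite{RR24} proved it on every Riemannian symmetric space $\X$ of noncompact type, with the Plancherel measure in place of the Lebesgue measure, and they asked what happens on locally symmetric spaces. Related bounds for spectral projectors are known for convex cocompact surfaces \cite{AGL23,HSTZ25} and for compact quotients of higher rank \cite{HHH26}. All these spaces have positive injectivity radius. It was observed in \cite{AGL23} that the bounds break down on surfaces with cusps.

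In this article we consider noncompact quotients of finite volume. We first answer the question of \cite{RR24} for their continuous and cuspidal spectra. The multipliers supported on a single eigenfunction then lead us to the global sup-norm problem for cusp forms, which we take up for $\GL(n)$.

\subsection{H\"ormander's theorem on locally symmetric spaces}
Let $\mathbf G$ be a connected semisimple group over $\Q$ of positive $\Q$-rank. Let $K$ be a maximal compact subgroup of $G=\mathbf G(\R)$, and let $\Gamma\subset\mathbf G(\Q)$ be an arithmetic subgroup. We put
\[
\X=G/K,\qquad d=\dim\X,\qquad \Y=\Gamma\backslash\X .
\]
By the arithmeticity theorem of Margulis, this covers, up to commensurability, all irreducible noncompact quotients of finite volume and rank at least two. Further notation is collected in Section \ref{sec_prelim}. We begin with a simple obstruction.

\begin{proposition}\label{prop_cont}
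Let $1<p\le2\le q<\infty$ with $p<q$. Let $B$ be a bounded operator on $L^2(\Y)$ which commutes with the Laplace--Beltrami operator $\Delta$ and is bounded from $L^p(\Y)$ to $L^q(\Y)$. Then $B$ vanishes on the continuous spectral subspace of $\Delta$.
\end{proposition}

We therefore turn to cusp forms. Let $\cB$ be an orthonormal basis of $L^2_{\rm cusp}(\Y)$ consisting of joint eigenfunctions of the invariant differential operators. The frequency $\lambda_\phi\ge1$ of $\phi\in\cB$ is defined by $(I-\Delta)\phi=\lambda_\phi^2\phi$. For a bounded function $m:\cB\to\C$ and a subset $E\subset\cB$ we set
\[
T_mf=\sum_{\phi\in\cB}m(\phi)\langle f,\phi\rangle\phi,\qquad
\cP(E)=\sup_{x\in\Y}\sum_{\phi\in E}|\phi(x)|^2 .
\]
On $\X$ itself, the quantity corresponding to $\cP$ is the Plancherel measure. On $\Y$ its growth is governed by
\begin{equation}\label{def_D}
D=d+\sum_{\alpha\in\Phi^+}m_\alpha(\hgt\alpha-1).
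\end{equation}
Here $\Phi^+$ is the set of positive $\Q$-roots, $m_\alpha$ is the multiplicity of $\alpha$, and $\hgt\alpha$ is the sum of its coefficients in terms of the simple roots.

\begin{theorem}\label{thm_mult}
Let $1<p\le2\le q<\infty$ with $p<q$. Then
\begin{equation}\label{eq_level}
\|T_m\|_{L^p(\Y)\to L^q(\Y)}\le C_{p,q}\ \sup_{t>0}\ t\,\cP\big(\{\phi:|m(\phi)|>t\}\big)^{\frac1p-\frac1q}.
\end{equation}
Moreover, for all $\lambda\ge1$,
\begin{equation}\label{eq_weyl}
\cP\big(\{\phi:\lambda_\phi\le\lambda\}\big)\le C\lambda^D .
\end{equation}
\end{theorem}

The inequality \eqref{eq_level} comes from a general argument, and the geometry enters through \eqref{eq_weyl}. Together they give the following criterion, which has a converse.

\begin{theorem}\label{thm_sharp}
Let $1<p\le2\le q<\infty$ with $p<q$. Then
\begin{equation}\label{eq_spec}
\|T_m\|_{L^p(\Y)\to L^q(\Y)}\le C\sup_{\phi\in\cB}\ \lambda_\phi^{D(\frac1p-\frac1q)}|m(\phi)|.
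\end{equation}
Conversely, there are a subgroup $\Gamma'\subset\Gamma$ of finite index and constants $c,\lambda_0>0$ with the following property. If $\varphi\ge0$ is nonincreasing and $m(\phi)=\varphi(\lambda_\phi)$, then on $\Y'=\Gamma'\backslash\X$ we have
\begin{equation}\label{eq_converse}
\|T_m\|_{L^p(\Y')\to L^q(\Y')}\ge c\sup_{\lambda\ge\lambda_0}\lambda^{D(\frac1p-\frac1q)}\varphi(\lambda).
\end{equation}
\end{theorem}

Let $P_{\rm cusp}$ be the orthogonal projection onto $L^2_{\rm cusp}$. The choices $\varphi(\lambda)=\lambda^{-s}$ and $\varphi(\lambda)=e^{-t(\lambda^2-1)}$ give the following estimates for potentials and for the heat semigroup.

\begin{corollary}
Let $p,q$ be as above. The operator $(I-\Delta)^{-s/2}P_{\rm cusp}$ is bounded from $L^p(\Y)$ to $L^q(\Y)$ when $s\ge D(\frac1p-\frac1q)$, and
\[
\|e^{t\Delta}P_{\rm cusp}\|_{L^p(\Y)\to L^q(\Y)}\le Ct^{-\frac D2(\frac1p-\frac1q)},\qquad 0<t\le1 .
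\]
On $\Y'$, both exponents are optimal.
\end{corollary}

On $\X$ the same statements hold with $d$ in place of $D$; see \cite{RR24}. The two numbers agree for real hyperbolic manifolds and for Hilbert modular varieties. They differ as soon as there is a rational root of height two. For $\Gamma=\PGL_n(\Z)$ we have
\begin{equation}\label{def_cn}
d=\frac{(n-1)(n+2)}2,\qquad D=d+2c_n,\qquad c_n:=\frac{n(n-1)(n-2)}{12}.
\end{equation}

\subsection{Sup-norms of cusp forms on $\GL(n)$}
For a multiplier supported on one eigenfunction, the quantity in \eqref{eq_level} is $\cP(\{\phi\})=\|\phi\|_\infty^2$. Let $\Gamma=\PGL_n(\Z)$, and let $\phi$ be an $L^2$-normalized Hecke--Maass cusp form of frequency $\lambda=\lambda_\phi$ with spectral parameter $(\mu_1,\dots,\mu_n)$. For $\kappa>0$ we call $\phi$ \emph{$\kappa$-regular} if $|\mu_i-\mu_j|\ge\kappa\lambda$ for all $i\ne j$.

Sarnak \cite{Sar04} proved that $|\phi|\lesssim\lambda^{n(n-1)/4}$ on compact sets. Brumley and Templier \cite{BT20} discovered that this bound fails globally for large $n$, because the Whittaker function is large high in the cusp. For regular forms they proved $\|\phi\|_\infty\gtrsim\lambda^{c_n-\eps}$. In the other direction, Blomer, Harcos and Maga \cite{BHM20} proved
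\begin{equation}\label{eq_BHM}
\|\phi\|_\infty\lesssim\lambda^{\frac{(n^2-2)(n+1)}8+\eps},
\end{equation}
and they obtained a better bound for $n=3$ in \cite{BHM19}. To our knowledge these are the best bounds available for general $n$. Their exponents grow like $n^3/12$ and $n^3/8$.

The estimate \eqref{eq_weyl} already gives $\|\phi\|_\infty\lesssim\lambda^{c_n+d/2}$. This improves \eqref{eq_BHM} for every $n\ge3$ and shows that $n^3/12$ is the correct leading term. We can go considerably further. Write $L_\phi=L(1,\phi,\Ad)$ for the adjoint $L$-value, and write $W_\phi$ for the first Whittaker coefficient of $\phi$.

\begin{theorem}\label{thm_all}
Let $n\ge7$ and $\eps>0$. Every $L^2$-normalized Hecke--Maass cusp form for $\PGL_n(\Z)$ satisfies
\[
\|\phi\|_\infty\le C_{n,\eps}\,L_\phi^{-1/2}\,\lambda_\phi^{c_n+\frac{n-1}2+\eps}.
\]
\end{theorem}

\begin{theorem}\label{thm_sup}
Let $n\ge7$, $k=\lfloor n/2\rfloor$ and $\kappa>0$. There is a constant $C=C_{n,\kappa}$ such that every $L^2$-normalized $\kappa$-regular Hecke--Maass cusp form for $\PGL_n(\Z)$ satisfies
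\begin{equation}\label{eq_reduction}
\|W_\phi\|_\infty\le\|\phi\|_\infty\le C\|W_\phi\|_\infty
\end{equation}
and
\begin{equation}\label{eq_twosided}
C^{-1}\lambda_\phi^{c_n+\frac k6}\le L_\phi^{1/2}\,\|\phi\|_\infty\le C\lambda_\phi^{c_n+\frac k2}.
\end{equation}
\end{theorem}

The function $L_\phi^{1/2}|W_\phi|$ depends only on the spectral parameter. Thus \eqref{eq_reduction} identifies the sup-norm of an individual cusp form, up to a constant factor, with the maximum of an explicit special function divided by $L_\phi^{1/2}$. The bounds \eqref{eq_twosided} determine the cubic and quadratic terms of the exponent. They also show that the excess over $c_n$ is of order exactly $n$. We do not determine the exact value of this excess.

For almost all forms the $L$-value can be removed.

\begin{corollary}\label{cor_almost}
Let $n,k,\kappa$ be as in Theorem \ref{thm_sup}, and let $0<\eps<1$. All but $O(\lambda^{d-\eps})$ of the $\kappa$-regular Hecke--Maass cusp forms with $\lambda_\phi\le\lambda$ satisfy
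\[
\lambda_\phi^{c_n+\frac k6-\eps}\lesssim\|\phi\|_\infty\lesssim\lambda_\phi^{c_n+\frac k2+\eps}.
\]
\end{corollary}

For small $\kappa$ the total number of these forms is of order $\lambda^d$, by the Weyl law \cite{MT21}.

\begin{remark}
We indicate where the methods come from.
\begin{enumerate}
\item The proof of \eqref{eq_weyl} keeps track of the frequency in the classical proof that cusp forms decay rapidly \cite{HC68}. For \eqref{eq_converse} we force cuspidality by a condition at one prime, as in the simple trace formula.
\item The use of Whittaker functions and Stade's formula for lower bounds is due to Brumley and Templier \cite{BT20}. So is the link between large values and the caustics of the Toda lattice, which they analysed for $n=3$. We determine the largest corank of these caustics for every $n$. It equals $\lfloor n/2\rfloor$, and it is attained for every regular spectral parameter.
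\item As in \cite{BHM20}, the upper bound combines a counting argument with a Fourier expansion. We add a Rankin--Selberg bound for the local mass of $\phi$. This confines the maximum to a region where the Fourier expansion is almost abelian and can be summed without loss.
\end{enumerate}
\end{remark}

The article is arranged as follows. Section \ref{sec_prelim} recalls the facts we need from reduction theory and from the theory of automorphic forms. Section \ref{sec_paley} contains pointwise estimates for cusp forms and a Paley type inequality. In Section \ref{sec_mult} we prove Proposition \ref{prop_cont} and Theorems \ref{thm_mult} and \ref{thm_sharp}. Section \ref{sec_whit} deals with Whittaker functions. Theorems \ref{thm_all} and \ref{thm_sup} and Corollary \ref{cor_almost} are proved in Section \ref{sec_sup}.

\section{Preliminaries}\label{sec_prelim}

\subsection{Generalities}
We write $X\lesssim Y$ if $X\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Constants may depend on $\mathbf G$, $\Gamma$, $\kappa$, the exponents and the Siegel set in use. They never depend on the frequency or on the cusp form. The letter $\eps$ denotes an arbitrarily small positive number and $R$ an arbitrarily large one; constants may depend on both.

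\subsection{Locally symmetric spaces}
Let $\mathbf S$ be a maximal $\Q$-split torus of $\mathbf G$, and let $\mathbf P=Z(\mathbf S)\mathbf N$ be a minimal rational parabolic subgroup. Put $A=\mathbf S(\R)^0$ and $N=\mathbf N(\R)$, and let $\mathbf P(\R)=MAN$ be the rational Langlands decomposition. We choose $K$ so that its Cartan involution preserves $A$. The Lie algebra of $N$ is $\bigoplus_{\alpha\in\Phi^+}\mathfrak g_\alpha$, and $m_\alpha=\dim\mathfrak g_\alpha$. A \emph{Siegel set} is a set
\[
\fS=\omega A_tK,\qquad A_t=\{a\in A:a^\beta\ge t\ \text{for all simple roots }\beta\},
\]
with $t>0$ and $\omega\subset MN$ compact. We use the following facts from \cite{Bor69}.
\begin{enumerate}
\item[(R1)] There are a Siegel set $\fS$ and a finite set $F\subset\mathbf G(\Q)$ with $G=\Gamma F\fS$.
\item[(R2)] For Siegel sets $\fS,\fS'$, only finitely many $\gamma\in\Gamma$ satisfy $\gamma\fS\cap\fS'\neq\emptyset$.
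\item[(R3)] The set $\bigcup_{a\in A_t}a^{-1}\omega a$ is bounded.
\item[(R4)] The group $\Gamma\cap U$ is cocompact in every rational unipotent subgroup $U$. The set $\log(\Gamma\cap N)$ is contained in a direct sum of lattices in the spaces $\mathfrak g_\alpha$.
\end{enumerate}
Rational conjugates of $\Gamma$ are again arithmetic. By (R1), it is therefore enough to prove pointwise estimates on a Siegel set.

We regard functions on $\Y$ as right $K$-invariant functions on $\Gamma\backslash G$. For a rational unipotent subgroup $U$ we write
\[
f_U(g)=\int_{(\Gamma\cap U)\backslash U}f(ug)\,du,
\]
where $du$ is the invariant probability measure. A function $f$ is \emph{cuspidal} if $f_U=0$ whenever $U$ is the unipotent radical of a proper rational parabolic subgroup. The Laplacian has discrete spectrum on $L^2_{\rm cusp}(\Y)$; see \cite{HC68}.

\subsection{Cusp forms on $\GL(n)$}\label{subsec_GL}
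Our reference here is \cite{Gol06}. Let $\mathbf G=\PGL_n$ and $\Gamma=\PGL_n(\Z)$. A point of $\X$ is represented by $z=x\cdot\mathrm{diag}(t_1,\dots,t_n)$, with $x$ upper unipotent and $t_j>0$. We put
\[
y_i=\frac{t_i}{t_{i+1}},\qquad\delta(y)=\prod_{i=1}^{n-1}y_i^{i(n-i)}.
\]
The positive roots are the products $y_i\cdots y_j$ with $1\le i\le j\le n-1$. Each $\Gamma$-orbit meets the Siegel set $|x_{ij}|\le\frac12$, $y_i\ge\frac{\sqrt3}2$.

Let $\phi$ be an $L^2$-normalized Hecke--Maass cusp form. Its spectral parameter satisfies $\sum\mu_j=0$ and $1+|\mu|\asymp\lambda_\phi$, and the multisets $\{\mu_j\}$ and $\{-\overline{\mu_j}\}$ coincide. By \cite{JS81}, we have $|\operatorname{Re}\mu_j|<\frac12$, and the Satake parameters at a prime $\ell$ have modulus between $\ell^{-1/2}$ and $\ell^{1/2}$. In particular, $\mu$ is purely imaginary if $\phi$ is $\kappa$-regular and $\kappa\lambda_\phi\ge1$.

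For $m\in\Z^{n-1}$ let $\psi_m(x)=\exp(2\pi i\sum m_ix_{i,i+1})$. The Fourier coefficient of $\phi$ at $\psi_m$ vanishes if some $m_i$ is zero. Otherwise
\begin{equation}\label{eq_coeff}
\int_{N(\Z)\backslash N}\phi(uz)\overline{\psi_m(u)}\,du=\psi_m(x)\frac{A_\phi(m)}{\delta(m)^{1/2}}\,W_\phi(my),
\end{equation}
where $m$ is replaced by $(|m_i|)$ in the last three factors, and $A_\phi(1,\dots,1)=1$. This defines $W_\phi$. The coefficients $A_\phi(m)$ are multiplicative and are given at prime powers by Schur polynomials in the Satake parameters. Since the product of these parameters is $1$, we get
\begin{equation}\label{eq_hecke}
|A_\phi(m)|\lesssim\prod_i|m_i|^{\theta_i+\eps},\qquad\theta_i=\tfrac12\min(i,n-i).
\end{equation}

Let $L(s)=L(s,\phi\times\widetilde\phi)$ be the Rankin--Selberg $L$-function. Its residue at $s=1$ is $L_\phi$, and its archimedean factor is $L_\infty(s)=\prod_{i,j}\Gamma_\R(s+\mu_i-\mu_j)$. For $s>1$ consider the Eisenstein series
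\[
E(z,s)=\sum_{w\in\Z^n\ \rm primitive}\Big(\frac{|\det z|}{\|wz\|^n}\Big)^{s}\ \ge\ \prod_iy_i^{is}.
\]
The Rankin--Selberg unfolding \cite[Chapter 12]{Gol06} and Stade's formula \cite{Sta02} give
\begin{align}
\int_\Y|\phi(z)|^2E(z,s)\,dz&=C_1(s)\frac{L_\infty(s)L(s)}{L_\infty(1)L_\phi},\label{eq_RS}\\
\int_{(0,\infty)^{n-1}}\frac{|W_\phi(y)|^2}{\delta(y)}\prod_iy_i^{is}\,\frac{dy_i}{y_i}&=C_2(s)\frac{L_\infty(s)}{L_\infty(1)L_\phi},\label{eq_stade}
\end{align}
where $C_1(s),C_2(s)>0$ depend only on $n$ and $s$. When $\mu$ is purely imaginary, \eqref{eq_stade} holds for all $s>0$. Finally, a theorem of Li \cite{Li10} gives
\begin{equation}\label{eq_Li}
L(1+\eps)\lesssim\lambda_\phi^\eps,\qquad L_\phi\lesssim\lambda_\phi^\eps .
\end{equation}

\section{Pointwise estimates and a Paley inequality for cusp forms}\label{sec_paley}

In this section $\mathbf G$ is arbitrary, $\fS=\omega A_tK$ is a Siegel set, and $\lambda\ge1$. A function of frequency $\lambda$ is roughly constant on balls of radius $1/\lambda$. We first count how often such a ball overlaps itself in $\Y$. Put
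\[
\cM_\lambda(a)=\prod_{\alpha\in\Phi^+}\max\big(1,a^\alpha/\lambda\big)^{m_\alpha}.
\]

\begin{lemma}\label{lem_count}
Let $a\in A_t$ and $g\in\omega aK$. Then
\[
\#\{\gamma\in\Gamma:\dist(gK,\gamma gK)\le2/\lambda\}\lesssim\cM_\lambda(a).
\]
\end{lemma}

\begin{proof}
The $2$-neighbourhood of $\fS$ is contained in $N\omega'A_{t'}K$ for some compact $\omega'\subset M$ and some $t'>0$. By (R4) it is contained in $(\Gamma\cap N)\fS'$ for a Siegel set $\fS'$. By (R2), the elements to be counted lie in a fixed finite set of cosets $(\Gamma\cap N)\gamma_0$. If $\gamma_1,\gamma_2$ are two of them in the same coset, then $u=\gamma_1^{}\gamma_2^{-1}$ belongs to $\Gamma\cap N$ and moves $gK$ by at most $4/\lambda$.

Write $gK=baK$ with $b\in\omega$. The orbit map $N\to\X$ is proper and bi-Lipschitz on bounded sets, so $|\Ad(a^{-1}b^{-1})\log u|\lesssim1/\lambda$. Applying $\Ad(a^{-1}ba)$, which is bounded by (R3), we obtain $|\Ad(a^{-1})\log u|\lesssim1/\lambda$. Thus the component of $\log u$ in $\mathfrak g_\alpha$ is $O(a^\alpha/\lambda)$, and (R4) gives the bound.
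\end{proof}

\begin{lemma}\label{lem_local}
Let $a\in A_t$ and $g\in\omega aK$.
\begin{enumerate}
\item Let $B_g\subset\Y$ be the image of the unit ball centred at $gK$. If $\phi\in\cB$ and $\lambda=\lambda_\phi$, then
\begin{equation}\label{eq_local}
|\phi(g)|^2\lesssim\lambda^d\cM_\lambda(a)\int_{B_g}|\phi|^2 .
\end{equation}
\item Let $U\subset N$ be a nontrivial rational subgroup which is normal in $\mathbf P(\R)$. Let $Y$ be the minimum of $a^\alpha$ over the roots occurring in $U$. If $f$ is a linear combination of elements of $\cB$ with $\lambda_\phi\le\lambda$, then for every integer $j\ge0$
\begin{equation}\label{eq_const}
|f(g)-f_U(g)|\le C_j\,(\lambda/Y)^{2j}\big(\lambda^d\cM_\lambda(a)\big)^{1/2}\|f\|_{L^2(\Y)}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale the ball $B(gK,1/\lambda)\subset\X$ to unit size. Interior elliptic estimates give, for every $r\ge0$,
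\[
\lambda^{-2r}|\nabla^rf(gK)|^2\le C_r\lambda^d\sum_{i\le r+d}\int_{B(gK,1/\lambda)}|\lambda^{-2i}\Delta^if|^2 .
\]
By Lemma \ref{lem_count}, the projection of this ball to $\Y$ has multiplicity $O(\cM_\lambda(a))$. This proves \eqref{eq_local}. It also shows that every left-invariant differential operator $Z$ of order $r$ on $G$ satisfies
\begin{equation}\label{eq_deriv}
|Zf(g)|\le C_Z\,\lambda^r\big(\lambda^d\cM_\lambda(a)\big)^{1/2}\|f\|_{L^2(\Y)}.
\end{equation}

Let $Z_1,\dots,Z_e$ be a basis of the Lie algebra of $U$. Then $\mathcal L=\sum Z_i^2$ is a Laplacian on the compact connected manifold $(\Gamma\cap U)\backslash U$, and its inverse on functions of mean zero is bounded in the sup-norm. For $F(u)=f(ug)$ it follows that
\[
|f(g)-f_U(g)|\le C_j\|\mathcal L^jF\|_\infty .
\]
Differentiating $F$ along $Z_i$ amounts to differentiating $f$ along the left-invariant vector field $\Ad(g^{-1})Z_i$. This vector has norm $O(1/Y)$, since $\omega$ is compact and normalizes $U$. As $u$ runs through a compact fundamental domain, $ug$ stays in a slightly larger Siegel set and has the same component $a$. Hence \eqref{eq_deriv} gives \eqref{eq_const}.
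\end{proof}

\begin{proposition}\label{prop_bern}
Let $f$ be a linear combination of elements of $\cB$ with $\lambda_\phi\le\lambda$. Let $g\in\omega aK\subset\fS$, and let $y$ be the maximum of $a^\beta$ over the simple roots $\beta$. Then
\[
|f(g)|\lesssim\lambda^{D/2}(1+y/\lambda)^{-R}\|f\|_{L^2(\Y)}.
\]
\end{proposition}

\begin{proof}
Since $a^\alpha\le y^{\hgt\alpha}$, the definition \eqref{def_D} gives
\begin{equation}\label{eq_MD}
\lambda^d\cM_\lambda(a)\le\lambda^D(1+y/\lambda)^{H},\qquad H=\sum_{\alpha\in\Phi^+}m_\alpha\hgt\alpha .
\end{equation}
Choose a simple root $\beta$ with $a^\beta=y$, and let $U$ be the unipotent radical of the corresponding maximal parabolic subgroup. Every root in $U$ involves $\beta$, so $Y\gtrsim y$. Also $f_U=0$. We now apply \eqref{eq_const}, with $j=0$ if $y\le\lambda$ and with $2j\ge R+H$ otherwise.
\end{proof}

The next result is a Paley type inequality for the set function $\cP$. Its proof is the splitting argument used by Chemin and Xu \cite{CX97} for Sobolev embeddings.

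\begin{proposition}\label{prop_paley}
Let $1<p\le2$. Let $u\ge0$ be a bounded function on $\cB$ such that $\cP(\{u>t\})\le1/t$ for all $t>0$. Then for all $f\in L^2(\Y)$,
\[
\Big(\sum_{\phi\in\cB}u(\phi)^{\frac2p-1}|\langle f,\phi\rangle|^2\Big)^{1/2}\le C_p\|f\|_{L^p(\Y)}.
\]
\end{proposition}

\begin{proof}
For $p=2$ this is Bessel's inequality. Let $p<2$, $q=p'$ and $\theta=\frac12-\frac1q$. By duality, it suffices to show that $\|F\|_q\lesssim1$ for finite sums $F=\sum u(\phi)^\theta a_\phi\phi$ with $\sum|a_\phi|^2=1$.

Write $F=F^t+F_t$, where $F^t$ contains the terms with $u(\phi)>t$. The Cauchy--Schwarz inequality and a dyadic decomposition give
\[
\|F^t\|_\infty^2\le\sum_{j\ge0}(2^{j+1}t)^{2\theta}(2^jt)^{-1}\lesssim t^{-2/q}.
\]
Hence $\|F^{t}\|_\infty\le s/2$ for $t=t(s)=Cs^{-q}$, if $C$ is large. By Chebyshev's inequality the set $\{|F|>s\}$ has measure at most $4s^{-2}\|F_{t(s)}\|_2^2$. Therefore
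\[
\|F\|_q^q\lesssim\int_0^\infty s^{q-3}\sum_{0<u(\phi)\le Cs^{-q}}u(\phi)^{2\theta}|a_\phi|^2\,ds\lesssim\sum_{u(\phi)>0}u(\phi)^{2\theta-\frac{q-2}q}|a_\phi|^2\le1 .\qedhere
\]
\end{proof}

\section{$L^p\to L^q$ Fourier multipliers on locally symmetric spaces}\label{sec_mult}

\begin{proof}[\textbf{Proof of Proposition \ref{prop_cont}}]
We show that $e^\Delta B$ is compact on $L^2(\Y)$. Passing to the adjoint if necessary, we may assume that $q>2$. Since $\Y$ has finite volume, $B$ maps $L^2$ to $L^q$. Thus $e^\Delta B$ maps the unit ball of $L^2$ to a set which is bounded both in $L^q$ and in $H^1$. Such a set is precompact in $L^2$, by Rellich's theorem on compact sets and H\"older's inequality on their complements.

The nonzero eigenspaces of $(e^\Delta B)^*e^\Delta B$ are finite-dimensional and invariant under $\Delta$. So they are spanned by eigenfunctions of $\Delta$, and $e^\Delta B$ vanishes on the continuous subspace. Since $e^\Delta$ is injective, so does $B$.
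\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_mult}}]
Put $1/r=1/p-1/q$. We may assume that the supremum in \eqref{eq_level} equals $1$. Then $u=|m|^r$ satisfies the hypothesis of Proposition \ref{prop_paley}. Write
\[
m=u^{\frac12-\frac1q}\cdot\operatorname{sgn}(m)\cdot u^{\frac1p-\frac12}.
\]
By that proposition, the last factor defines a bounded operator from $L^p$ to $L^2$. The middle factor is bounded on $L^2$. The first factor is bounded from $L^2$ to $L^q$, by the same proposition for $q'$ and duality. This proves \eqref{eq_level}.

For \eqref{eq_weyl}, fix $x\in\Y$ and apply Proposition \ref{prop_bern} at $x$ to $f=\sum_{\lambda_\phi\le\lambda}\overline{\phi(x)}\phi$. This function satisfies $f(x)=\|f\|_2^2=\sum_{\lambda_\phi\le\lambda}|\phi(x)|^2$.
\end{proof}

To prove the converse we construct cuspidal functions which concentrate where all simple roots have size $\lambda$. Let $N_2\subset N$ be the subgroup whose Lie algebra is the sum of the root spaces of height at least two.

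\begin{lemma}\label{lem_rep}
There is a finite-dimensional representation $\sigma$ of $\Gamma$ with finite image and the following properties.
\begin{enumerate}
\item It has no nonzero vector fixed by $\Gamma\cap U$, if $U$ is the unipotent radical of a proper rational parabolic subgroup.
\item It has a nonzero vector fixed by $\Gamma\cap N_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell$ be a large prime at which $\mathbf G$ splits, and let $\mathbf H$ be the reduction modulo $\ell$ of the adjoint group. There are finitely many $\Gamma$-conjugacy classes of rational parabolic subgroups. So for large $\ell$, the map $\Gamma\to\mathbf H(\mathbb F_\ell)$ sends each group $\Gamma\cap U$ in (1) onto the unipotent radical of a proper parabolic subgroup of $\mathbf H(\mathbb F_\ell)$.

For large $\ell$, a Coxeter torus of $\mathbf H(\mathbb F_\ell)$ has a character in general position. The associated Deligne--Lusztig representation is irreducible and cuspidal, and it occurs in the Gelfand--Graev representation \cite[Theorems 8.3 and 10.7]{DL76}. Let $\sigma$ be its pullback to $\Gamma$. Cuspidality is property (1).

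Choose a Borel subgroup inside the reduction of $\mathbf P$. Its simple roots restrict on $\mathbf S$ to zero or to simple rational roots. Hence a nondegenerate character of its unipotent radical is trivial on the image of $\Gamma\cap N_2$. A Whittaker vector now gives (2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_sharp}}]
Put $1/r=1/p-1/q$. If $|m(\phi)|\le\lambda_\phi^{-D/r}$, then $\cP(\{|m|>t\})\lesssim t^{-r}$ by \eqref{eq_weyl}. So \eqref{eq_spec} follows from \eqref{eq_level}.

For the converse we may replace $\Gamma$ by a neat subgroup of finite index. Let $\sigma$ be as in Lemma \ref{lem_rep}, let $\chi$ be its character, and put $\Gamma'=\ker\sigma$. Let $c_0>0$ be a small constant and let $\lambda$ be large. Define $a\in A$ by $a^\beta=c_0\lambda$ for every simple root $\beta$, and put $x=aK$. Then $\cM_\lambda(a)\asymp\lambda^{D-d}$. Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\eta=1$ near $0$, and set
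\[
f(z)=\lambda^d\sum_{\gamma\in\Gamma}\chi(\gamma)\,\eta\big(\lambda\dist(x,\gamma z)\big).
\]
This is a smooth, compactly supported function on $\Y'$. If $U$ is as in Lemma \ref{lem_rep}(1), the sum of the translates of $f$ by $(\Gamma\cap U)/(\Gamma'\cap U)$ is zero. Hence $f$ is cuspidal. Unfolding and Lemma \ref{lem_count} give
\begin{equation}\label{eq_test}
\|\nabla^jf\|_1\lesssim\lambda^j,\qquad\|\nabla^jf\|_\infty\lesssim\lambda^{D+j},\qquad j=0,1,2 .
\end{equation}

We claim that $|f(x)|\gtrsim\lambda^D$. Suppose that $\dist(x,\gamma x)\le1/\lambda$. Then $\Ad(a^{-1}\gamma a)$ is bounded. In a rational basis of weight vectors, each entry of $\Ad(\gamma)$ which lowers the height is therefore $O(1/(c_0\lambda))$. These entries have bounded denominators, so they vanish, and $\gamma\in\mathbf P(\Q)$. The Levi component of $\gamma$ lies in a fixed neat arithmetic group and moves the origin by $O(1/\lambda)$, so it is trivial. Thus $\gamma\in N$. The components of $\log\gamma$ in the simple root spaces are $O(c_0)$, and by (R4) they vanish if $c_0$ is small. It follows that
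\[
f(x)=\lambda^d\sum_{\gamma\in\Gamma\cap N_2}\chi(\gamma)F(\gamma),\qquad F(u)=\eta\big(\lambda\dist(x,ux)\big).
\]
For $w$ in a compact subset of $N_2$ we have $\dist(x,wx)\lesssim\lambda^{-2}$, and hence $|F(uw)-F(u)|\lesssim\lambda^{-1}$. By Lemma \ref{lem_count}, the sum of $F$ over any coset of $\Gamma'\cap N_2$ in $\Gamma\cap N_2$ is therefore
\[
\frac1{\operatorname{vol}((\Gamma'\cap N_2)\backslash N_2)}\int_{N_2}F(u)\,du+O(\lambda^{D-d-1}).
\]
The integral is comparable to $\prod_{\hgt\alpha\ge2}(a^\alpha/\lambda)^{m_\alpha}\asymp\lambda^{D-d}$. The sum of $\chi$ over the cosets is positive by Lemma \ref{lem_rep}(2). This proves the claim.

By \eqref{eq_test}, we have $|f|\gtrsim\lambda^D$ on a ball of radius comparable to $1/\lambda$ about $x$. By Lemma \ref{lem_count}, the image of this ball in $\Y'$ has volume $\gtrsim\lambda^{-D}$. Hence $\|f\|_2^2\gtrsim\lambda^D$. On the other hand, \eqref{eq_test} gives $\|(I-\Delta)f\|_2^2\lesssim\lambda^{D+4}$. So, for a large constant $C$, the cusp forms with $\lambda_\phi\le C\lambda$ carry at least half of $\|f\|_2^2$. Using \eqref{eq_test} once more, we get
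\[
\varphi(C\lambda)\lambda^D\lesssim\langle T_mf,f\rangle\le\|T_m\|_{L^p\to L^q}\|f\|_p\|f\|_{q'}\lesssim\|T_m\|_{L^p\to L^q}\,\lambda^{\frac D{p'}+\frac Dq}.
\]
This is \eqref{eq_converse}.
\end{proof}

\section{Whittaker functions and the Toda lattice}\label{sec_whit}

From now on $\Gamma=\PGL_n(\Z)$, $k=\lfloor n/2\rfloor$, and $\phi$ is an $L^2$-normalized Hecke--Maass cusp form. We write
\[
\lambda=\lambda_\phi,\qquad h=1/\lambda,\qquad b_i=2\pi y_i/\lambda .
\]
This section is devoted to the following estimates.

\begin{proposition}\label{prop_W}
Let $n\ge2$, and let $\phi$ be $\kappa$-regular with $\lambda$ large. Then
\begin{align}
|W_\phi(y)|&\lesssim L_\phi^{-1/2}\lambda^{c_n+\frac k2}\prod_{i=1}^{n-1}b_i^{\frac{i(n-i)}2-\eps}(1+b_i)^{-R},\label{eq_Wup}\\
\|W_\phi\|_\infty&\gtrsim L_\phi^{-1/2}\lambda^{c_n+\frac k6}.\label{eq_Wlow}
\end{align}
Moreover, there is a compact set $\mathcal K\subset(0,\infty)^{n-1}$, depending only on $n$ and $\kappa$, such that
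\begin{equation}\label{eq_Wmass}
\int_{\mathcal K}|W_\phi(\lambda b/2\pi)|^2\,db\gtrsim L_\phi^{-1}\lambda^{2c_n}.
\end{equation}
\end{proposition}

Put $q_i=\log b_i$ and $\omega(q)=\prod_ib_i^i$, and normalize the Whittaker function by
\begin{equation}\label{def_v}
W_\phi(y)=L_\phi^{-1/2}\lambda^{c_n}\delta(b)^{1/2}v(q).
\end{equation}
By Stirling's formula, $L_\infty(s)/L_\infty(1)\asymp\lambda^{(s-1)n(n-1)/2}$ for each fixed $s>0$. Since $\sum_ii(n-i)=2c_n+n(n-1)/2$, formula \eqref{eq_stade} becomes
\begin{equation}\label{eq_vnorm}
\int_{\R^{n-1}}|v(q)|^2\omega(q)^s\,dq\asymp1\qquad\text{for each fixed }s>0 .
\end{equation}

Let $\xi\in\R^{n-1}$ be the variable dual to $q$, and put $p_j=\xi_j-\xi_{j-1}$, with $\xi_0=\xi_n=0$. Let $J(q,\xi)$ be the symmetric tridiagonal matrix with diagonal entries $p_1,\dots,p_n$ and off-diagonal entries $b_1,\dots,b_{n-1}$. The vector $\nu=\mu/(i\lambda)$ is real and ranges over a compact set of vectors with distinct entries and sum zero. Define $H_2,\dots,H_n$ by
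\[
\det(X-J(q,\xi))-\prod_{j=1}^n(X-\nu_j)=\sum_{j=2}^nH_j(q,\xi)X^{n-j}.
\]
After the substitution $\xi=-ih\partial_q$, the factors in each term of this determinant commute, because $b_i$ never occurs together with $p_i$ or $p_{i+1}$. So the resulting differential operators are formally self-adjoint. By Kostant's description of Whittaker functions as eigenfunctions of the quantum Toda lattice \cite{Kos79,Giv97}, we have
\begin{equation}\label{eq_toda}
H_j(q,-ih\partial_q)\,v=0,\qquad 2\le j\le n .
\end{equation}
Depending on conventions one has to replace $\nu$ by $-\nu$, which makes no difference below. The equation for $j=2$ reads
\begin{equation}\label{eq_schr}
\Big(-h^2\Delta_0+2\sum_ib_i^2-|\nu|^2\Big)v=0,
\end{equation}
where $\Delta_0$ is the Laplacian of a Euclidean metric on $\R^{n-1}$.

To obtain estimates which are uniform as some $b_i$ tend to zero, we also allow off-diagonal entries $\beta_ie^{q_i}$ with parameters $\beta_i\ge0$. For positive $\beta_i$ this is just a translation in $q$. Let $\Lambda$ be the common zero set of the $H_j$, that is, the set where $J$ has spectrum $\nu$. The \emph{corank} of a point of $\Lambda$ is the dimension of the space of tangent vectors to $\Lambda$ at that point which are annihilated by $dq$.

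\begin{lemma}\label{lem_corank}
The differentials $dH_j$ are independent on $\Lambda$, and $\Lambda$ is a Lagrangian submanifold. Every point of $\Lambda$ has corank at most $k$. If all $\beta_i=1$, then $\Lambda$ is connected and contains a point of corank exactly $k$, which depends continuously on $\nu$.
\end{lemma}

\begin{proof}
Assume first that the off-diagonal entries are positive. Let $(u_{ij})_{i}$ be a unit eigenvector of $J$ with eigenvalue $\nu_j$. By the inverse spectral theorem for Jacobi matrices \cite{Mos75}, the ordered eigenvalues and the weights $(u_{1j}^2)_j$ are global coordinates on the set of such matrices, and the weights range over the open simplex. Hence the $dH_j$ are independent and $\Lambda$ is connected. The $H_j$ Poisson commute \cite{Mos75}, so $\Lambda$ is Lagrangian.

If only the diagonal of $J$ is varied, then $\dot\nu_j=\sum_i\dot p_iu_{ij}^2$. If all these numbers vanish, then $\sum_i\dot p_i=0$ automatically. So the corank equals $n-\operatorname{rank}(u_{ij}^2)$. The three-term recurrence gives $u_{ij}=u_{1j}\pi_{i-1}(\nu_j)$, where $\pi_{i-1}$ is a polynomial of degree exactly $i-1$. For $i\le\lceil n/2\rceil$, the polynomials $\pi_{i-1}^2$ have distinct degrees at most $n-1$. They are therefore linearly independent as functions on $\{\nu_1,\dots,\nu_n\}$. Thus the rank is at least $\lceil n/2\rceil$, and the corank is at most $k$.

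If some $\beta_i$ vanish, then $J$ is a direct sum of Jacobi matrices of sizes $n_1,n_2,\dots$ with disjoint spectra. We apply the same arguments to each block and use $\sum_r\lfloor n_r/2\rfloor\le k$.

For the last assertion we use the classical persymmetric Jacobi matrix with spectrum $\nu$; see \cite{dBG78}. Choose $J$ so that $u_{1j}^2$ is proportional to $\prod_{i\neq j}|\nu_j-\nu_i|^{-1}$. The residues of the $(1,n)$ entry of the resolvent give
\[
|u_{1j}u_{nj}|=b_1\cdots b_{n-1}\prod_{i\ne j}|\nu_j-\nu_i|^{-1}.
\]
Hence $u_{nj}^2=u_{1j}^2$ for all $j$. By uniqueness in the inverse spectral theorem, $J$ is unchanged when the order of the coordinates is reversed. Its spectrum is simple, so $u_{n+1-i,j}^2=u_{ij}^2$. The matrix $(u_{ij}^2)$ then has at most $\lceil n/2\rceil$ distinct rows, and the corank is $k$.
\end{proof}

We next recall the local form of a joint solution of \eqref{eq_toda}. This is standard; see \cite{Dui74} for Lagrangian distributions and \cite{Zwo12} for the semiclassical calculus.

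Let $(q_0,\xi_0)\in\Lambda$ have corank $r$. Make a linear change of variables $q=(q',q'')$, with $q''\in\R^r$, so that the tangent vectors annihilated by $dq$ form the $\xi''$-space. Since $\Lambda$ is Lagrangian, $dq''$ vanishes on the tangent space, and $(q',\xi'')$ are local coordinates on $\Lambda$. So near this point
\begin{equation}\label{eq_S}
\Lambda=\{q''=\partial_{\xi''}S,\ \xi'=-\partial_{q'}S\},\qquad\partial^2_{\xi''}S(q_0',\xi_0'')=0,
\end{equation}
for a smooth real function $S(q',\xi'')$. Let $\chi=\chi_1(-ih\partial_q)\chi_0(q)$, where $\chi_0,\chi_1$ are cutoffs with small support which equal $1$ near $q_0$ and $\xi_0$. The Hamilton vector fields $V_j$ of the $H_j$ form a commuting frame on $\Lambda$. Let $\varrho$ be the positive density which takes the value $1$ on this frame.

\begin{lemma}\label{lem_normal}
Let $v$ solve \eqref{eq_toda} on $B(q_0,1)$, with $\|v\|_{L^2(B(q_0,1))}\lesssim1$. Then
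\begin{equation}\label{eq_normal}
\chi v(q)=(2\pi h)^{-r/2}\int e^{\frac ih(q''\cdot\xi''-S(q',\xi''))}a(q',\xi'')\,d\xi''+O(h^\infty),
\end{equation}
where $a$ is bounded in $C_c^\infty$. Near $(q_0',\xi_0'')$ we have $|a|^2\,dq'd\xi''=\alpha\varrho+O(h)$ for a number $\alpha=\alpha(h)\ge0$. All bounds are locally uniform in $(\beta,\nu)$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the unitary semiclassical Fourier transform in $q''$, and put $a=e^{iS/h}\mathcal F(\chi v)$. The operator $e^{iS/h}\mathcal F$ carries $\Lambda$ to the zero section. By independence of the $dH_j$, the transformed symbols generate the ideal of functions vanishing on the zero section. So each derivative $-ih\partial$ in the variables $(q',\xi'')$ is microlocally a combination of the transformed operators, up to $h$ times an operator of order zero. By induction, all derivatives of $a$ are bounded in $L^2$. Outside a compact set $a$ is negligible. Inverting $\mathcal F$ gives \eqref{eq_normal}.

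On smooth amplitudes the transformed operators act as $-ih(V_j+\frac12\operatorname{div}V_j+ir_j)+O(h^2)$. The functions $r_j$ are real, because the operators are formally self-adjoint. Hence $\operatorname{div}(|a|^2V_j)=O(h)$ where the cutoffs equal $1$. The density $\varrho$ is invariant under all $V_j$, and the $V_j$ form a frame. This gives the second assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop_W}}]
\emph{The upper bound.} Fix $q_0$, write $b=e^{q_0}$, and put $B=\max_ib_i$. Let $C_0$ be a large constant.

Suppose that $B\le C_0$. We translate $q_0$ to the origin, so that $\beta=b$. The triples $(\beta,\nu,\xi)$ with $\beta\in[0,C_0]^{n-1}$ and $(0,\xi)\in\Lambda$ form a compact set, which is covered by finitely many of the charts above. Microlocally away from $\Lambda$ one of the equations \eqref{eq_toda} is elliptic, and \eqref{eq_schr} is elliptic for large $\xi$, so $v$ is negligible there. By \eqref{eq_normal} and Lemma \ref{lem_corank},
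\[
|v(q_0)|\lesssim h^{-k/2}\|v\|_{L^2(B(q_0,1))}.
\]

Suppose that $B\ge C_0$. Then \eqref{eq_schr} gives $\Delta_0|v|\ge c(B/h)^2|v|$ on $B(q_0,1)$ in the sense of distributions. The mean value inequality for such subsolutions gives $|v(q_0)|\lesssim(h/B)^R\|v\|_{L^2(B(q_0,1))}$.

In both cases \eqref{eq_vnorm} gives $\|v\|_{L^2(B(q_0,1))}\lesssim\omega(q_0)^{-s/2}$ for every $s>0$. Taking $s$ small and using \eqref{def_v}, we obtain \eqref{eq_Wup}.

\emph{The mass on a compact set.} Multiply \eqref{eq_schr} by $\overline v\,\omega\,\zeta^2$, where $\zeta$ is a cutoff with bounded gradient, and integrate by parts. Letting $\zeta$ increase to $1$ and using \eqref{eq_vnorm}, we get
\[
\int\Big(\sum_ib_i^2\Big)|v|^2\omega\,dq\lesssim1 .
\]
So the region $\max b_i\ge C$ contributes $O(C^{-2})$ to $\int|v|^2\omega\,dq$. By \eqref{eq_vnorm} with $s=\frac12$, the region $\omega\le1/C$ contributes $O(C^{-1/2})$. For large $C$ it follows that
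\begin{equation}\label{eq_vmass}
\int_{\{\max b_i\le C,\ \omega\ge1/C\}}|v|^2\,dq\gtrsim1 .
\end{equation}
The domain of integration is compact, and \eqref{eq_Wmass} follows.

\emph{The lower bound.} Take all $\beta_i=1$, and let $(q_0,\xi_0)$ be the point of corank $k$ from Lemma \ref{lem_corank}. Choose a compact connected subset of $\Lambda$ which contains this point and all points lying over a neighbourhood of the set in \eqref{eq_vmass}. Cover it by finitely many charts as in Lemma \ref{lem_normal}. These choices can be made locally uniformly in $\nu$.

For a microlocal cutoff $\chi'$ supported in one chart, we have $\|\chi'v\|_2^2=\alpha\int_\Lambda|\chi'|^2\varrho+O(h)$. So the numbers $\alpha$ of overlapping charts agree up to $O(h)$. By connectedness they all agree up to $O(h)$, and by \eqref{eq_vmass} they are bounded below. Thus in the chart at $(q_0,\xi_0)$, where $r=k$, we have $|a(q_0',\xi_0'')|\gtrsim1$.

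Let $\theta\ge0$ be a nonzero smooth function on $\R^k$ supported in a small ball about the origin, and consider
\[
I=\int\theta\big(h^{-1/3}(\xi''-\xi_0'')\big)\,e^{\frac ihq_0''\cdot\xi''}\,\mathcal F(\chi v)(q_0',\xi'')\,d\xi''.
\]
Here $\mathcal F(\chi v)=e^{-iS/h}a$. By \eqref{eq_S}, the phase $q_0''\cdot\xi''-S(q_0',\xi'')$ differs from a constant by $O(|\xi''-\xi_0''|^3)$. If the support of $\theta$ is small enough, the integrand hardly oscillates, and $|I|\gtrsim h^{k/3}$. On the other hand, $I$ is the integral of $\chi v(q_0',\cdot)$ against a function of $q''$ whose $L^1$ norm is $O(h^{k/2})$. Hence $\|\chi v\|_\infty\gtrsim h^{-k/6}$. The operator $\chi_1(-ih\partial_q)$ is uniformly bounded on $L^\infty$, so
\[
\sup_{B(q_0,1)}|v|\gtrsim h^{-k/6}.
\]
Together with \eqref{def_v}, this proves \eqref{eq_Wlow}.
\end{proof}

\section{Sup-norms of cusp forms on $\GL(n)$}\label{sec_sup}

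Throughout this section $n\ge7$, and $z$ lies in the Siegel set of Section \ref{subsec_GL}. There are only finitely many forms of bounded frequency, so we may assume that $\lambda$ is large. By Proposition \ref{prop_bern},
\begin{equation}\label{eq_high}
|\phi(z)|\lesssim1\qquad\text{if }\ \max_iy_i\ge\lambda^{1+\eps}.
\end{equation}
By \eqref{eq_Li}, this is smaller than all the bounds we are going to prove. We therefore assume from now on that $\max_iy_i\le\lambda^{1+\eps}$.

\subsection{An estimate from the local mass}

\begin{lemma}\label{lem_bulk}
We have $|\phi(z)|\lesssim L_\phi^{-1/2}\lambda^{c_n+\frac{n-1}2+O(\eps)}$. If moreover $y_iy_{i+1}\le\lambda^{1+\eps}$ for some $i$ with $2\le i\le n-3$, then
\begin{equation}\label{eq_bulk}
|\phi(z)|\lesssim L_\phi^{-1/2}\lambda^{c_n+\frac14+O(\eps)}.
\end{equation}
\end{lemma}

\begin{proof}
By Stirling's formula and \eqref{eq_Li}, the right side of \eqref{eq_RS} at $s=1+\eps$ is $O(L_\phi^{-1}\lambda^{O(\eps)})$. On the unit ball about $z$ we have $E(\cdot,1+\eps)\gtrsim\prod_iy_i^i$. Hence
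\[
\int_{B_z}|\phi|^2\lesssim L_\phi^{-1}\lambda^{O(\eps)}\prod_iy_i^{-i}.
\]
The same argument for the dual form gives this bound with $y_i^{-(n-i)}$ in place of $y_i^{-i}$. We insert the geometric mean of the two bounds into \eqref{eq_local}. Since $d=n-1+|\Phi^+|$, we get
\[
|\phi(z)|^2\lesssim L_\phi^{-1}\lambda^{\mathcal E(a)+O(\eps)},\qquad\text{where }y_i=\lambda^{a_i},
\]
and
\[
\mathcal E(a)=n-1+\sum_{i\le j}\max(1,a_i+\dots+a_j)-\frac n2\sum_ia_i .
\]
The function $\mathcal E$ is Lipschitz. At the cost of a factor $\lambda^{O(\eps)}$, we may therefore assume that $a\in[0,1]^{n-1}$, and in the second case also that $a_i+a_{i+1}\le1$. Both conditions define polytopes with vertices in $\{0,1\}^{n-1}$. Since $\mathcal E$ is convex, it suffices to bound it at these vertices.

For a vertex $a$ let $Z=\{j:a_j=0\}$ and $t=|Z|$. Let $\iota(Z)$ be the number of nonempty intervals of integers contained in $Z$, so that $\iota(Z)\le t(t+1)/2$. Exactly $j(n-j)$ positive roots involve $y_j$. Hence
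\begin{equation}\label{eq_vertex}
\mathcal E(a)-2c_n=n-1-\sum_{j\in Z}\Big(j(n-j)-\frac n2\Big)+\iota(Z).
\end{equation}
The summand equals $\frac n2-1$ for $j\in\{1,n-1\}$, and it is at least $\frac{3n}2-4$ for all other $j$.

If $Z\subset\{1,n-1\}$, then \eqref{eq_vertex} equals $n-1-t(\frac n2-2)\le n-1$. Suppose now that $Z$ meets $\{2,\dots,n-2\}$, as it does at every vertex of the second polytope. If $t\le n-4$, then \eqref{eq_vertex} is at most
\begin{multline*}
n-1-\Big(\frac{3n}2-4\Big)-(t-1)\Big(\frac n2-1\Big)+\frac{t(t+1)}2\\
=4-\frac n2-\frac{(t-1)(n-4-t)}2\le\frac12 .
\end{multline*}
If $t\ge n-3$, then at least $t-2\ge2$ elements of $Z$ lie in $\{2,\dots,n-2\}$, and \eqref{eq_vertex} is at most
\[
1-(t-2)\Big(\frac{3n}2-4\Big)+\frac{t(t+1)}2=4-\frac{(t-2)(3n-11-t)}2\le0 .
\]
Here we used $3n-11-t\ge2n-10\ge4$. Both assertions follow.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_all}}]
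Combine \eqref{eq_high} with the first assertion of Lemma \ref{lem_bulk}.
\end{proof}

\subsection{An estimate from the Fourier expansion}

\begin{lemma}\label{lem_top}
Let $\phi$ be $\kappa$-regular. If $y_iy_{i+1}\ge\lambda^{1+\eps}$ for all $i$ with $2\le i\le n-3$, then
\[
|\phi(z)|\lesssim\|W_\phi\|_\infty+L_\phi^{-1/2}\lambda^{c_n+\frac k2-\frac{n-4}2+O(\eps)}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the unipotent radical of the standard parabolic subgroup of type $(2,1,\dots,1,2)$, and let $V=[U,U]$. Every root in $V$ contains a product $y_iy_{i+1}$ with $2\le i\le n-3$. By \eqref{eq_const} and \eqref{eq_MD}, we have $\phi(z)=\phi_V(z)+O(\lambda^{-R})$.

We expand $u\mapsto\phi_V(uz)$ in characters of $U/V$. These are indexed by
\[
(\zeta,m_3,\dots,m_{n-3},\zeta')\in\Z^2\times\Z^{n-5}\times\Z^2 .
\]
If one of these components is zero, the character is trivial on the unipotent radical of a maximal parabolic subgroup. The coefficient then vanishes by cuspidality.

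Let $\Gamma_\infty\subset\SL_2(\Z)$ be the upper unipotent subgroup. Embed two copies of $\SL_2(\Z)$ in the upper left and lower right corners of $\GL_n(\Z)$. Each $\zeta\ne0$ is obtained from a character $\exp(2\pi im_2x_{23})$, with $m_2\ge1$, by a unique $\gamma\in\Gamma_\infty\backslash\SL_2(\Z)$ in the first copy. In the same way, $\zeta'$ determines $m_{n-2}\ge1$ and an element $\gamma'$ of the second copy. The coefficients of the resulting standard characters are periodic in $x_{12}$ and $x_{n-1,n}$, and we expand in these two variables as well. By \eqref{eq_coeff},
\begin{equation}\label{eq_expand}
|\phi_V(z)|\lesssim\sum_{\gamma,\gamma'\in\Gamma_\infty\backslash\SL_2(\Z)}\ \sum_{m_1,\dots,m_{n-1}\ge1}\frac{|A_\phi(m)|}{\delta(m)^{1/2}}\,\big|W_\phi\big(m\,y(\gamma\gamma'z)\big)\big| .
\end{equation}
Put $j=|\gamma_{21}(x_{12}+iy_1)+\gamma_{22}|$, and define $j'$ in the same way from $\gamma'$ and $x_{n-1,n}+iy_{n-1}$. Then
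\[
y(\gamma\gamma'z)=\big(y_1j^{-2},\ y_2j,\ y_3,\dots,y_{n-3},\ y_{n-2}j',\ y_{n-1}j'^{-2}\big).
\]

There are four pairs with $\gamma_{21}=\gamma_{21}'=0$. For all $i$ we have $\frac{i(n-i)}2-\theta_i\ge\frac{n-2}2>1$. So by \eqref{eq_hecke} the series $\sum_m|A_\phi(m)|\delta(m)^{-1/2}$ is bounded, and these pairs contribute $O(\|W_\phi\|_\infty)$.

For the other pairs we use \eqref{eq_Wup}. For $b>0$ we have
\[
\sum_{m\ge1}m^{\theta_i+\eps-\frac{i(n-i)}2}(mb)^{\frac{i(n-i)}2-\eps}(1+mb)^{-2R}\lesssim b^{e_i-\eps}(1+b)^{-R},
\]
where $e_i=\frac{i(n-i)}2-\theta_i-1>0$. Thus the inner sum in \eqref{eq_expand} is at most a constant times
\begin{equation}\label{eq_inner}
L_\phi^{-1/2}\lambda^{c_n+\frac k2}\prod_i\widetilde b_i^{\,e_i-\eps}(1+\widetilde b_i)^{-R},\qquad\widetilde b=\frac{2\pi}\lambda\,y(\gamma\gamma'z).
\end{equation}
Each factor of this product is bounded. Only the first two depend on $\gamma$, and only the last two depend on $\gamma'$.

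We sum the first two factors over all $\gamma$ with $\gamma_{21}\neq0$. Note that $e_1=\frac{n-4}2$ and $e_2=n-4=2e_1$. The number of such $\gamma$ with $j\le X$ is $O(X^2/y_1)$, and it is zero if $X<y_1$. So, with $b_i=2\pi y_i/\lambda$, the sum is at most
\begin{align*}
b_1^{e_1-\eps}b_2^{e_2-\eps}\sum_{\gamma_{21}\ne0}j^{\eps}(1+b_2j)^{-R}
&\lesssim\lambda^{O(\eps)}\,b_1^{e_1}\,b_2^{n-6}\,y_1^{-1}(1+b_2y_1)^{3-R}\\
&\lesssim\lambda^{-e_1+O(\eps)}\,y_1^{e_1-1-(n-6)}\lesssim\lambda^{-e_1+O(\eps)}.
\end{align*}
In the last step we used $e_1-1-(n-6)=\frac{6-n}2<0$ and $y_1\ge\frac{\sqrt3}2$. The same bound holds for the sum of the last two factors over all $\gamma'$ with $\gamma_{21}'\neq0$. Hence the remaining pairs contribute $O(L_\phi^{-1/2}\lambda^{c_n+\frac k2-e_1+O(\eps)})$, as required.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_sup}}]
The inequality $\|W_\phi\|_\infty\le\|\phi\|_\infty$ follows from \eqref{eq_coeff}. For the opposite inequality, note that \eqref{eq_high}, \eqref{eq_bulk} and Lemma \ref{lem_top} together cover the Siegel set. Since $n\ge7$, we have
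\[
\frac14<\frac k6\qquad\text{and}\qquad\frac k2-\frac{n-4}2<\frac k6 .
\]
Fix $\eps$ small in terms of $n$. By \eqref{eq_Wlow} and \eqref{eq_Li}, all three estimates are then $O(\|W_\phi\|_\infty)$. This proves \eqref{eq_reduction}. The bounds \eqref{eq_twosided} now follow from \eqref{eq_Wup} and \eqref{eq_Wlow}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor_almost}}]
The lower bound holds for all $\kappa$-regular forms, by \eqref{eq_twosided} and \eqref{eq_Li}.

For the upper bound, consider the $\kappa$-regular forms with $X<\lambda_\phi\le2X$, where $X$ is large. By \eqref{eq_Wmass}, there is a fixed compact set $\mathcal K'\subset(0,\infty)^{n-1}$ such that all of them satisfy
\[
L_\phi^{-1}X^{2c_n}\lesssim\int_{\mathcal K'}|W_\phi(Xb)|^2\,db .
\]
By \eqref{eq_coeff}, $|W_\phi(y)|^2$ is at most the mean of $|\phi|^2$ over the $N$-orbit with coordinates $y$. Summing over $\phi$ and using \eqref{eq_weyl} and \eqref{def_cn}, we get
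\[
\sum_\phi L_\phi^{-1}\lesssim X^{D-2c_n}=X^d .
\]
So $L_\phi\ge X^{-\eps}$ for all but $O(X^{d-\eps})$ of these forms, and for the others \eqref{eq_twosided} gives the upper bound. It remains to sum over dyadic values $X\le\lambda$.
\end{proof}

\section*{Final remarks}
We end with three questions that our arguments leave open.
\begin{enumerate}
\item By \eqref{eq_reduction}, finding the exact exponent in \eqref{eq_twosided} is a problem about the singularities of the projection $\Lambda\to\R^{n-1}$. The excess over $c_n$ is $1/6$ for the Whittaker function on $\GL(2)$. The cusp singularity found in \cite{BT20} for self-dual parameters on $\GL(3)$ gives $1/4$, and our lower bound is $n/12$ for even $n$. Is the excess equal to $n/12$ for generic spectral parameters?
\item Does \eqref{eq_reduction} remain true for $n\le6$, or for spectral parameters near the walls?
\item We have not treated the residual spectrum. A multiplier which is bounded from $L^p$ to $L^q$ must vanish on every eigenfunction outside $L^q\cap L^{p'}$. What is the sharp size condition on the remaining residual eigenfunctions?
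\end{enumerate}

\end{document}
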